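# A Liouville structure on a four-dimensional 2-handlebody that is not homotopic to a Weinstein structure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a Liouville domain that is diffeomorphic to the 4-ball with 2-handles attached, but is not Liouville homotopic to a Weinstein domain. Thus a Liouville domain of half-dimensional topological type need not be Weinstein up to homotopy.

## 1. Introduction

A *Liouville domain* is a compact manifold $W$ with a 1-form $\lambda$ such that $d\lambda$ is symplectic and the vector field $Z$ defined by $\iota_Zd\lambda=\lambda$ points outward along $\partial W$. It is *Weinstein* if $Z$ is gradient-like for a Morse function having $\partial W$ as a regular level set. A *Liouville homotopy* is a smooth path of Liouville domain structures on $W$.

A Weinstein domain of dimension $2n$ is built from handles of index at most $n$. The following problem is well known. We quote it from Breen and Christian [BC, Question 1.2].

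**Question.** Let $(W,\lambda)$ be a Liouville domain with the homotopy type of a half-dimensional CW complex. Must $\lambda$ admit a Liouville homotopy to a Weinstein structure?

### Previous results

Non-Weinstein Liouville domains were constructed by McDuff [Mc], Geiges [G1], Mitsumatsu [Mi], Massot–Niederkrüger–Wendl [MNW] and Huang [Hu]. As noted in [BC], these examples are detected by their failure to have half-dimensional homotopy type.

The results on the Question itself have pointed in the positive direction. Eliashberg, Ogawa and Yoshiyasu [EOY] proved that a stabilized Liouville manifold of half-dimensional Morse type is symplectomorphic to a Weinstein manifold. Breen and Christian proved that the stabilizations of Huang's torus bundle domains are Liouville homotopic to Weinstein domains. In October 2026, Hozoori [Ho] proposed candidate counterexamples and recorded the problem as open.

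### New results

We answer the Question negatively. A *2-handlebody* is a compact 4-manifold built from handles of index at most 2.

**Theorem A.** *There is a four-dimensional Liouville domain $(W,\lambda)$ such that*

1. *$W$ is diffeomorphic to $B^4$ with 2-handles attached, and so is homotopy equivalent to a wedge of 2-spheres;*
2. *$\lambda$ is not Liouville homotopic to a Weinstein structure.*

*One can take $\partial W$ to be hyperbolic. Property (2) also holds for the boundary sum of $W$ with any connected Weinstein 4-domain. Consequently, every finitely presented group is the fundamental group of infinitely many 2-handlebodies carrying a Liouville structure that is not homotopic to a Weinstein structure.*

Turning a handle decomposition upside down gives the following fact.

> $(*)$ If $V$ is a connected 2-handlebody, then $\partial V$ is connected and $\pi_1(\partial V)\to\pi_1(V)$ is onto.

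We first construct a Liouville domain that violates $(*)$ in a way that 2-handles can repair.

**Theorem B.** *There is a connected Liouville 4-domain $V$ with connected boundary such that the image of $\pi_1(\partial V)$ is a proper subgroup of $\pi_1(V)$, but normally generates $\pi_1(V)$.*

Normal generation lets us cancel all the 3-handles of $V$ by attaching 2-handles, whatever their framings (Section 4). Symplectically, however, the result remembers $V$. We use Weinstein handles attached along Legendrian leaves of tori around transverse knots, and call them *toral handles* (Section 3.1).

**Theorem C.** *Let $W$ be obtained from a Liouville 4-domain $V$ by attaching toral handles in pairwise disjoint standard solid tori. If $W$ is Liouville homotopic to a Weinstein domain, then $V$ is a 2-handlebody.*

### Origin of the method

The strategy comes from Lidman and Sivek's work on reducible surgeries [LS]. They apply Eliashberg's filling by holomorphic discs [E] to a sphere in the boundary of a Legendrian surgery trace. This cuts the trace into pieces that are again Stein, and they then show that such pieces cannot exist. We replace the sphere by a torus and cut along a single disc with boundary on it. The piece that cannot exist is $V$.

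Theorem C has two close relatives. Christian and Menke [CM] split exact fillings along mixed tori. Breen, Roy and Wang [BRW] prove in a recent preprint that Lagrangian discs with Legendrian boundary in Weinstein 4-domains are cocores, up to Weinstein deformation equivalence. This is a more general statement of the same kind as Theorem C. Our proof is direct and uses neither paper.

Like the Question, Theorem A concerns homotopies of compact domains. We do not decide whether the completion of $W$ is symplectomorphic to a Weinstein manifold, or whether the smooth manifold $W$ carries some unrelated Stein structure.

### Conventions

We write $\widehat X$ for the completion of a Liouville domain $X$, and $\xi$ for the cooriented contact structure on its boundary. Each contact form for $\xi$ determines a hypersurface in $\widehat X$. Replacing $\partial X$ by this hypersurface changes $X$ by a Liouville homotopy.

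By the neighbourhood theorem for transverse knots, every transverse link is tangent to the Reeb field of some contact form. For this and other standard contact topology, see [G2]. Angles take values in $S^1=\mathbb R/2\pi\mathbb Z$.

## 2. Proof of Theorem B

We take a Liouville domain with two boundary components and remove a Lagrangian annulus that crosses it three times.

### 2.1. Removing a Lagrangian annulus

The next lemma combines two standard devices: perturbing a Lagrangian surface to a symplectic one, and giving a primitive a residue along a symplectic surface.

**Lemma 2.1.** *Let $(X,\lambda)$ be a Liouville 4-domain, and let $L\subset X$ be a properly embedded annulus with $\lambda|_L=0$. Then the exterior of $L$ carries a Liouville domain structure.*

*Proof.* Put $\omega=d\lambda$. The field $Z$ is tangent to $L$, so $L$ extends to a $Z$-invariant cylinder $\widehat L\subset\widehat X$.

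*Step 1: making the annulus symplectic.* Choose coordinates $(x,\theta)\in\mathbb R\times S^1$ on $\widehat L$ in which $Z=\pm\partial_x$ for $\pm x\gg0$. Let $\beta=g(x)\,d\theta$, where $g'>0$ and $g=\pm e^{|x|}$ for $\pm x\gg0$. Then $d\beta$ is an area form, and $\mathcal L_Z\beta=\beta$ outside a compact set.

Extend $\beta$ to a 1-form on $\widehat X$ with the same homogeneity at infinity, and define $v$ by $\iota_v\omega=\beta$. The field $v$ commutes with $Z$ outside a compact set, so its flow $F_\varepsilon$ is complete. We have
$$F_\varepsilon^*\omega|_{\widehat L}=(\varepsilon+O(\varepsilon^2))\,d\beta,$$
uniformly on $\widehat L$ by homogeneity. For small $\varepsilon>0$, the cylinder $\widehat B=F_\varepsilon(\widehat L)$ is therefore symplectic. At infinity it is the cone over a link. This link is transverse, because the cone is symplectic.

Choose a contact form whose Reeb field $R$ is tangent to the link. Scale it by a large constant, replace $X$ by the corresponding domain, and put $B=\widehat B\cap X$. The pair $(X,B)$ is diffeomorphic to the original pair $(X,L)$.

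Let $\sigma$ be the collar coordinate, so that $\partial X=\{\sigma=0\}$ and $d\sigma(Z)=1$. Near $\partial B$ we have $TB=\langle Z,R\rangle$. Hence
$$d\sigma\ \text{vanishes on the symplectic normal planes of }\widehat B\text{ near }\partial B.\tag{1}$$

*Step 2: removing it.* By the symplectic neighbourhood theorem, a slightly larger annulus $B^+\subset\widehat B$ has a neighbourhood $B^+\times\{r\le r_0\}$ on which
$$\omega=\omega|_{B^+}+r\,dr\wedge d\varphi .$$
Take $r_0$ so small that the part of this neighbourhood over $\partial B^+$ misses $X$. Choose $\chi(r)$ equal to $1$ for $r\le r_0/2$ and to $0$ near $r_0$. On $X\setminus B$ put
$$\lambda_\delta=\lambda-\delta\chi(r)\,d\varphi,\qquad\delta>0 .$$

Outside $\{r<r_0/2\}$, these forms converge smoothly to $\lambda$ as $\delta\to0$. So for small $\delta$ the form $d\lambda_\delta$ is symplectic there, and its Liouville field $Z_\delta$ points outward along $\partial X$.

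On $\{0<r\le r_0/2\}$ we have $d\lambda_\delta=\omega$ and
$$Z_\delta=Z-\frac{\delta}{r}\,\partial_r .$$
By (1), $d\sigma(\partial_r)=O(r)$ near $\partial B$. Thus $d\sigma(Z_\delta)=1-O(\delta)$ uniformly along this part of $\partial X\setminus B$. Fix $\delta$ so small that this is positive.

Since $dr(Z)$ is bounded, $dr(Z_\delta)<0$ on $\{r=r_1\}$ for small $r_1>0$. So $Z_\delta$ points outward along both faces of $X\setminus\{r<r_1\}$. It still does so after the corner is rounded. ∎

### 2.2. The annulus

We start with the torus bundle example of Geiges and Mitsumatsu [G1, Mi]. Let
$$A=\begin{pmatrix}4&1\\3&1\end{pmatrix}\in SL_2(\mathbb Z).$$
Choose linear coordinates $(u,v)$ on $\mathbb R^2$ in which $A(u,v)=(e^{-\tau}u,e^{\tau}v)$, with $\tau>0$. Put
$$M=(T^2\times\mathbb R)/\big((q,t)\sim(Aq,t+\tau)\big),\qquad Q=[-1,1]_s\times M,$$
$$\lambda=s\,e^t\,du+e^{-t}\,dv .$$
This form is well defined on $Q$. One computes
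$$(d\lambda)^2=-2\,ds\wedge du\wedge dt\wedge dv,\qquad Z=2s\,\partial_s-\partial_t,$$
so $Q$ is a Liouville domain.

Since $|\det(A-I)|=3$, the map $A$ has three fixed points on $T^2$. Their suspensions are disjoint circles $\gamma_1,\gamma_2,\gamma_3\subset M$. The form $\lambda$ vanishes on each annulus $L_i=[-1,1]\times\gamma_i$.

Next we attach two symplectic round 1-handles (see [Av] and [CM, §2]). The model is the product of $T^*S^1$ with a two-dimensional Weinstein 1-handle:
$$\lambda_H=p\,d\theta-x\,dy-2y\,dx,\qquad Z_H=p\,\partial_p-x\,\partial_x+2y\,\partial_y .$$
The hypersurfaces $\{x=\pm1\}$ contain the Legendrian circles $\{p=y=0\}$. As in Weinstein's construction [W], the handle can be attached along any two disjoint Legendrian knots in the boundary of a Liouville domain, and the result is a Liouville domain. Smoothly, one attaches $S^1\times[-1,1]\times D^2$ along $S^1\times\{\pm1\}\times D^2$. The Liouville form vanishes on the core annulus $\{p=y=0,\ |x|\le1\}$.

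Attach a round handle $H_+$ along $\{1\}\times(\gamma_1\cup\gamma_2)$, and a round handle $H_-$ along $\{-1\}\times(\gamma_2\cup\gamma_3)$. Call their cores $C_+$ and $C_-$, and put
$$X=Q\cup H_+\cup H_-,\qquad L=L_1\cup C_+\cup L_2\cup C_-\cup L_3 .$$
The five pieces of $L$ join smoothly, because each is tangent to the Liouville field. So $L$ is a properly embedded annulus with $\lambda|_L=0$.

The boundary of $X$ has two components, $\partial_-X$ and $\partial_+X$. The annulus $L$ runs from $\{-1\}\times\gamma_1\subset\partial_-X$ to $\{1\}\times\gamma_3\subset\partial_+X$.

Let $V$ be the exterior of $L$, with the Liouville structure of Lemma 2.1.

### 2.3. The fundamental group

The manifold $V$ is connected. So is $\partial V$, because the normal circle bundle of $L$ joins what remains of $\partial_-X$ to what remains of $\partial_+X$. The map $\pi_1(V)\to\pi_1(X)$ is onto, and its kernel is normally generated by a meridian of $L$.

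*The boundary normally generates.* The group $\pi_1(X)$ is generated by $\pi_1(M)$ together with one loop through each of $H_+$ and $H_-$. These generators can be chosen to be freely homotopic into $\partial X$, and hence, by general position, into $\partial X\cap V$. The meridian of $L$ also lies in $\partial V$. Thus the image of $\pi_1(\partial V)$ normally generates $\pi_1(V)$.

*The boundary does not generate.* Define a map $f$ from $X$ to a wedge of two circles $a$ and $b$. It collapses $Q$ to the base point, and sends $H_+$ around $a$ and $H_-$ around $b$ using the coordinate $x$. The induced map $f_*:\pi_1(X)\to F(a,b)$ is onto.

Let $\ell$ be a spanning arc of $L$ from $\partial_-X$ to $\partial_+X$. With suitable orientations of $a$ and $b$,
$$f(\partial_+X)\subset a,\qquad f(\partial_-X)\subset b,\qquad f(\ell)=ab .$$

The boundary $\partial V$ lies in the union of $\partial X$ and a closed tubular neighbourhood of $L$. This union deformation retracts to $P=\partial X\cup L$. By van Kampen's theorem, $\pi_1(P)$ is generated by $\pi_1(\partial_-X)$ and $\ell\,\pi_1(\partial_+X)\,\ell^{-1}$. Therefore
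$$f_*\pi_1(\partial V)\subset\big\langle\, b,\ (ab)\,a\,(ab)^{-1}\big\rangle .$$

Now map $F(a,b)$ onto the symmetric group $S_3$ by $a\mapsto(12)$ and $b\mapsto(23)$. These images satisfy $aba=bab$, so $(ab)a(ab)^{-1}$ and $b$ have the same image. Hence $\pi_1(V)$ maps onto $S_3$, while $\pi_1(\partial V)$ maps into a subgroup of order 2. This proves Theorem B. ∎

## 3. Proof of Theorem C

### 3.1. Toral handles

A *standard solid torus* in a contact 3-manifold is an embedded copy of
$$N=S^1_\theta\times\{\rho\le\rho_0\},\qquad \xi=\ker\alpha_0,\qquad \alpha_0=d\theta+\rho\,d\varphi,$$
where $(\sqrt\rho,\varphi)$ are polar coordinates on the disc. Every knot is $C^0$-close and isotopic to a transverse knot, and hence to the core of a thin standard solid torus.

For an integer $n>1/\rho_0$, the curve
$$K=\{\rho=1/n,\ \varphi+n\theta=0\}$$
is Legendrian and smoothly isotopic to the core. A *toral handle* is a Weinstein 2-handle attached along such a $K$. Its smooth framing is $-n-1$, relative to the framing $\varphi=\mathrm{const}$ of the core.

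We fix a model for the attachment. Put $\psi=\varphi+n\theta$ and $p=1/\rho-n$. Then
$$\alpha_0/\rho=d\psi+p\,d\theta,\qquad K=\{\psi=p=0\}.\tag{2}$$
We may assume that this is the boundary contact form near $K$.

The handle lies in $\mathbb C_x\times\mathbb C_y$, with
$$\lambda_h=-x\cdot dy-2\,y\cdot dx,\qquad Z_h=-x\cdot\partial_x+2\,y\cdot\partial_y,$$
where the dot is the real scalar product. It is attached by the map
$$(\theta,\psi,p)\longmapsto(x,y)=\big(e^{i\theta},\,-(\psi+ip)e^{i\theta}\big),\tag{3}$$
which pulls $\lambda_h$ back to $d\psi+p\,d\theta$.

### 3.2. Anchored discs

Let $(W,\lambda)$ be a Liouville 4-domain. We use the following terms.

- An almost complex structure $J$ is *admissible* if it is $d\lambda$-compatible and $J\xi=\xi$ along $\partial W$.
- A *fibred torus* is an embedded torus $T\subset\partial W$ with a fibration $\pi:T\to S^1$ such that $\lambda|_T$ is a positive function times $d\pi$.
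- A properly embedded oriented disc $\Delta$ is *anchored on $T$* if $\partial\Delta\subset T$, the map $\pi:\partial\Delta\to S^1$ is an orientation-preserving diffeomorphism, and the framing of $\partial\Delta$ given by $T$ extends to a normal framing of $\Delta$.

A fibred torus is nowhere tangent to $\xi$, so it is totally real for every admissible $J$.

**Proposition 3.1.** *Let $W$ be obtained from $V$ by attaching $k$ toral handles in disjoint standard solid tori. After moving $\partial W$ in the completion, there are disjoint fibred tori $T_1,\dots,T_k$, an admissible $J$, and disjoint $J$-holomorphic discs $\Delta_i$ anchored on $T_i$, such that the exterior of $\Delta_1\cup\dots\cup\Delta_k$ is diffeomorphic to $V$.*

*Proof.* The constructions for different handles take place in disjoint regions, so we describe one. Fix $\rho_1\in(1/n,\rho_0)$ such that the handle is attached inside $\{\rho<\rho_1\}$. Let
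$$m=\{\theta=0,\ \rho=\rho_1\},$$
oriented by $\varphi$. This is a positively transverse knot in both $\partial V$ and $\partial W$.

*Step 1: a fibred torus in $\partial W$.* The circle action $(\theta,\varphi)\mapsto(\theta+c,\varphi-nc)$ on $N$ is free and preserves $\xi$. Its generator $E$ satisfies $\alpha_0(E)=1-n\rho$. Under (3) it becomes the diagonal rotation of $\mathbb C\times\mathbb C$, which preserves $\lambda_h$.

Identify $\partial W$ with the set of Liouville trajectories crossing it. Then $N$ is replaced by
$$N'=(N\setminus K)\cup K',$$
where $K'=\{x=0,\ |y|=1\}$ is the belt circle. A neighbourhood of $K'$ in $N'$ is identified with a neighbourhood in $\{|y|=1\}$. So the action extends to a free contact action on $N'$.

The quotient $N'/S^1$ is a compact surface obtained from a punctured disc by adding one point. It is therefore a disc, and $N'$ is a solid torus.

The locus in $N'$ where $E\in\xi$ is
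$$T'=(\{\rho=1/n\}\setminus K)\cup K' .$$
Near $K'$ it is the smooth surface $\{|y|=1,\ x\in\mathbb Ry\}$. Thus $T'$ is the preimage of an embedded circle in $N'/S^1$, and is a torus.

The region between $T'$ and $\{\rho=\rho_1\}$ is a circle bundle over an annulus. Give it coordinates $(\vartheta,r,\zeta)\in S^1\times[0,1]\times S^1$, with $E=\partial_\vartheta$ and $T'=\{r=0\}$. Choose them so that, near $r=1$, we have $\vartheta=\theta$, $\zeta=\psi$, and $r$ is an increasing function of $\rho$. Then $m=\{r=1,\ \vartheta=0\}$.

An invariant contact form on this region is $f\,d\vartheta+\beta$, where $f$ is a function and $\beta$ a 1-form on the annulus. We have $f=0$ at $r=0$ and $f<0$ for $r>0$. The contact condition reads
$$f\,d\beta+\beta\wedge df\neq0 .$$
At $r=0$ it gives $\beta(\partial_\zeta)\ne0$.

For $r>0$, rescale the contact form to $-d\vartheta+\eta$, where $\eta=\beta/|f|$. The contact condition now says that $d\eta$ never vanishes. Hence
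$$I(r)=\int_{\{r\}\times S^1}\eta$$
is strictly monotone on $(0,1]$. By (2), $I=2\pi/(n-1/\rho)$ near $r=1$, which is positive and decreasing. So $I>0$ on all of $(0,1]$.

It follows that $\beta(\partial_\zeta)>0$ at $r=0$. Thus $T'$ is a fibred torus, with fibration $\zeta$.

*Step 2: moving the torus onto $m$.* For $r>0$ and $g:S^1\to\mathbb R$, the curve $\{\vartheta=g(\zeta)\}$ at level $r$ is positively transverse exactly when
$$g'<\eta(\partial_\zeta).$$
This condition is convex in $g$. It holds for the periodic function $G_r$ defined by
$$G_r'=\eta(\partial_\zeta)-I(r)/2\pi,\qquad G_r(0)=0 .$$
The curve given by $g=0$ is positively transverse for $r$ near $1$, and also for $r$ near $0$, including $r=0$.

Take $g_r=\chi(r)G_r$, where the cutoff $\chi$ vanishes near $0$ and $1$ and equals $1$ outside those two neighbourhoods. This gives an isotopy of transverse knots $m_r$, with $m_r$ lying on the torus at level $r$. It runs from the section $m_0=\{\vartheta=0\}$ of $T'$ to $m_1=m$.

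Extend it to a contact isotopy supported in the interior of $N'$ [G2, §2.6], and let $T$ be the final image of $T'$. Then $T$ is a fibred torus with section $m$. The level tori frame the knots $m_r$ continuously. So the framing of $m$ given by $T$ is homotopic to the one given by $\{\rho=\rho_1\}$, which is $\partial_\theta$.

*Step 3: the disc.* On the symplectization of $N$ in $\widehat V$, write
$$\lambda=\mu\,d\theta+\nu\,d\varphi,\qquad \mu>0,\quad\nu=\mu\rho .$$
Choose a positive smooth function $\kappa(\nu)$ that is constant near $0$, equals $\nu/\rho_1$ for $\nu\ge\nu_1$, and has $\nu/\kappa(\nu)$ nondecreasing. Take $\nu_1$ and $\kappa|_{[0,\nu_1]}$ so small that the part $\{\nu\le\nu_1\}$ of the plane
$$\widehat\Delta=\{\theta=0,\ \mu=\kappa(\nu)\}$$
lies in the interior of $V$.

This plane is symplectic, since $d\lambda$ restricts to $d\nu\wedge d\varphi$. For $\nu\ge\nu_1$ it is the cone over $m$. It therefore misses the attaching region and defines a plane in $\widehat W$.

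Move $\partial W$ outward so that its Reeb field is tangent to $m$, and put $\Delta=\widehat\Delta\cap W$. The field $\partial_\theta$ is nowhere tangent to $\Delta$, so $\Delta$ is anchored on $T$. Along $\partial\Delta$, the symplectic normal bundle of $\Delta$ is $\xi$. Hence some admissible $J$ makes $\Delta$ holomorphic.

Finally, $\Delta$ is isotopic to the meridian disc $\{\theta=0,\ \rho\le\rho_1\}$ with its interior pushed into $V$. That meridian disc meets $K$ transversely in one point. So $\Delta$ is properly isotopic in $W$ to a small pushed-in meridian disc of $K$, and hence to the cocore of the handle. The exterior of the cocores is $V$. ∎

### 3.3. The discs persist

We use three standard results about holomorphic discs in a four-manifold, with boundary on a compact totally real surface $T$.

**Compactness** [FZ, IS]. Consider discs that are holomorphic for a smoothly convergent sequence of tame almost complex structures, lie in a compact set, and have bounded area. A subsequence Gromov converges to a stable tree of discs and spheres, with the same total relative homotopy class. If the limit is a single disc, the convergence is smooth after reparametrization.

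**Automatic transversality** [HLS]. An immersed holomorphic disc is Fredholm regular if its normal bundle, with the boundary condition induced by $T$, has Maslov index at least $-1$.

**Positivity and adjunction** ([MW], [MS, Appendix E]; see [Hut, §3] for the relative formula). Isolated intersections of holomorphic curves count positively. Let $u:(D,\partial D)\to(W,T)$, with $T\subset\partial W$, be a holomorphic disc that is an embedding on the preimage of a neighbourhood of $\partial W$. Let $e$ be a vector field along $\partial u$ that is tangent to $T$ and transverse to $\partial u$. Then
$$u\cdot u^e=c_1(u;e)-1+2\delta(u).\tag{4}$$
Here $u^e$ is a perturbation of $u$ whose boundary is pushed along $e$. The term $c_1(u;e)$ is the Chern number of $u^*TW$ relative to the boundary frame formed by $e$ and the tangent to $\partial u$. The integer $\delta(u)\ge0$ vanishes exactly when $u$ is an embedding.

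**Proposition 3.2.** *Let $\lambda_t$, $t\in[0,1]$, be a Liouville homotopy on $W$ inducing a fixed contact structure $\xi$, and let $J_t$ be a smooth family of admissible almost complex structures. Let $T_1,\dots,T_k$ be disjoint fibred tori. Then any system of disjoint $J_0$-holomorphic discs $\Delta_i$ anchored on $T_i$ is isotopic, through disjoint anchored discs, to a $J_1$-holomorphic system.*

*Proof.* Extend the structures slightly beyond $\partial W$. The boundary is strictly $J_t$-convex. So it has a defining function $h\le0$ that is $J_t$-plurisubharmonic near $\partial W$ for all $t$. On $T\partial W$, the form $-dh\circ J_t$ is a positive multiple of $\lambda_t$.

*Boundary behaviour.* This is the argument of [E]. Let $u:(D,\partial D)\to(W,T_i)$ be a nonconstant $J_t$-holomorphic disc.

By the strong maximum principle, the set of interior points mapped to $\partial W$ is open and closed in $\operatorname{int}D$. If it were nonempty, $u$ would lie in $\partial W$ and be tangent to $\xi$. Then $u^*\lambda_t=0$ and $u$ would have zero area. So interior points map to interior points.

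The Hopf lemma now gives $\partial_r(h\circ u)>0$ along $\partial D$. By the Cauchy–Riemann equation, $\lambda_t$ is positive on the oriented tangent to $u|_{\partial D}$. Thus
$$\pi\circ u|_{\partial D}\ \text{is a covering of }S^1\text{ of degree }d(u)\ge1.\tag{5}$$
By Stokes' theorem, the area of $u$ is at most $C\,d(u)$, with $C$ independent of $u$ and $t$.

Let $\mathcal S\subset[0,1]$ be the set of $t$ for which the given system is isotopic, through disjoint anchored discs, to a $J_t$-holomorphic one. It contains $0$. We show that it is open and closed.

*Openness.* By the framing condition, an anchored disc has normal Maslov index $0$. So it is regular, and the implicit function theorem gives $C^1$-close holomorphic discs with boundary on $T_i$ for nearby $t$. These discs lie in $W$, because the original discs meet $\partial W$ transversely and only along their boundaries. They remain embedded, disjoint and anchored, and are isotopic to the original ones.

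*Closedness.* Let $t_j\to t$ with $t_j\in\mathcal S$, and let $u_{i,j}$ parametrize the corresponding discs. They have degree $1$, so their areas are bounded. Pass to a Gromov convergent subsequence.

Exactness excludes nonconstant spheres. The degrees of the nonconstant disc components add up to $1$, so by (5) there is exactly one such component. Stability then excludes constant components. Thus, after reparametrization, $u_{i,j}$ converges smoothly to a $J_t$-holomorphic disc $u_i$ of degree $1$.

By the boundary analysis, $u_i$ is an embedding on the preimage of a neighbourhood of $\partial W$. Apply (4) with $e$ tangent to the fibres of $T_i$. The numbers $u\cdot u^e$ and $c_1(u;e)$ are the same for $u_i$ as for $u_{i,j}$ with $j$ large. So $\delta(u_i)=0$, and $u_i$ is embedded.

For $i\ne i'$, the discs $u_i$ and $u_{i'}$ have disjoint boundaries and intersection number zero. By positivity they are disjoint. The limit system is $C^1$-close to the systems at $t_j$, so it is anchored and isotopic to them. Hence $t\in\mathcal S$. ∎

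### 3.4. Conclusion

Suppose that $W$, as in Theorem C, is Liouville homotopic to a Weinstein domain. By Cieliebak and Eliashberg [CE, Theorem 1.1(a) and Chapter 13], every Weinstein domain is homotopic to one induced by a Stein structure.

So there is a Liouville homotopy $\lambda_t$ from the structure of Proposition 3.1 to $\lambda_1=-d\Phi\circ J_1$. Here $\Phi$ is strictly $J_1$-plurisubharmonic and has $\partial W$ as its regular maximal level set. By Gray stability, we may pull back by an isotopy and assume that the boundary contact structure is constant.

The structure $J_1$ is admissible for $\lambda_1$. For each $t$, the admissible structures form a nonempty contractible space. So we can join the $J$ of Proposition 3.1 to $J_1$ by a path $J_t$ of admissible structures. Proposition 3.2 then gives a union $\Delta$ of disjoint embedded $J_1$-holomorphic discs, transverse to $\partial W$, whose exterior is diffeomorphic to $V$.

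Perturb $\Phi$ slightly in the interior, keeping it strictly plurisubharmonic. We can arrange that $\Phi$ and $\Phi|_\Delta$ are Morse, with distinct critical values, and that no critical point of $\Phi$ lies on $\Delta$. The critical points of $\Phi$ have index at most 2. Those of $\Phi|_\Delta$ have index at most 1, because $\Phi|_\Delta$ is strictly subharmonic.

Now build the exterior of $\Delta$ from the sublevel sets of $\Phi$. A critical point of $\Phi$ of index $j$ contributes a $j$-handle. A critical point of $\Phi|_\Delta$ of index $j$ contributes a $(j+1)$-handle [GS, §6.2]. All these handles have index at most 2, so $V$ is a 2-handlebody. This proves Theorem C. ∎

## 4. Cancelling handles with arbitrary framings

A toral handle can be attached along any knot type, but its framing may have to be very negative. We therefore need a smooth construction that works for all framings.

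A *move* on a 4-manifold with boundary consists of two steps. First we name an isotopy class of knots in the boundary. Then a 2-handle is attached along a knot in that class, with a framing that we do not control.

**Proposition 4.1.** *Let $V$ be a compact connected oriented 4-manifold with connected nonempty boundary $Y$. Suppose that the image of $\pi_1(Y)$ normally generates $\pi_1(V)$. Then in finitely many moves we can reach a manifold diffeomorphic to $B^4$ with 2-handles attached.*

*Proof.* *Step 1: algebraic cancellation.* Build $V$ upside down, starting from $Y\times[0,1]$ and using no 0-handles. Let $x_1,\dots,x_g$ be the 1-handles, and let $Y_1$ be the level just after them. Then $\pi_1(Y_1)=\pi_1(Y)*F$, where $F$ is free on the $x_i$. Let $q:\pi_1(Y_1)\to F$ be the projection.

An oriented loop in $Y_1$ that is transverse to the belt spheres of the 1-handles spells a cyclic word in the $x_i^{\pm1}$. This word represents the conjugacy class of its image under $q$.

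The hypothesis says that the images under $q$ of the attaching circles of the 2-handles normally generate $F$. Introduce $g$ cancelling pairs of 2- and 3-handles. Sliding a new 2-handle over an old one multiplies its class by any chosen conjugate of the old class or of its inverse. So we can arrange that the new attaching circles $w_1,\dots,w_g$ satisfy
$$q(w_i)\ \text{is conjugate to}\ x_i .\tag{6}$$
Let $l\ge g$ be the total number of intersection points of $w_1,\dots,w_g$ with the belt spheres.

*Step 2: geometric cancellation.* Suppose that $l>g$. By (6), the cyclic word of some $w_i$ contains two adjacent letters that are inverse to each other.

Cutting $Y_1$ along the belt spheres gives a manifold $Y^\circ$, which we identify with $Y$ minus $2g$ open balls. The two letters give an arc $c$ of $w_i$, properly embedded in $Y^\circ$, with both ends on the same boundary sphere. Join its ends by an arc $d$ on that sphere whose interior misses all the $w_j$. We name the isotopy class of the knot $c\cup d$ in $Y$.

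Whatever framing is given, there is a thin embedded annulus $\mathcal A\subset Y^\circ$ with the following properties:

- its boundary consists of $c\cup d$ and a parallel knot $k$;
- it meets $\partial Y^\circ$ only in $d$, and meets $\bigcup_jw_j$ only in $c$;
- it induces the given framing on $k$.

Indeed, every framing is obtained by twisting the annulus along $c$. The diffeomorphism type of the result of the move depends only on the framed isotopy class in $Y$. So we may attach the new handle along this particular $k$.

Upside down, the new manifold is built from its boundary by attaching the dual of the new handle, and then the old handles. The knot $k$ misses the feet of the 1-handles and the circles $w_j$. So the dual handle can be postponed until after the $x_j$ and the $w_j$ have been attached.

In this decomposition, $Y^\circ$ is replaced by its surgery along $k$, and the arcs of the $w_j$ are unchanged. A meridian disc of the surgery torus caps off $\mathcal A$. We obtain an embedded disc bounded by $c\cup d$, whose interior misses the belt spheres and all the $w_j$.

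Isotope $c$ across this disc and through the belt sphere, carrying the later handles along. This preserves (6) and lowers $l$ by 2.

After finitely many such moves we have $l=g$. Then $w_i$ meets the belt sphere of $x_i$ once and misses the others, so all the 1-handles cancel. The decomposition relative to the boundary now has no 0- or 1-handles. Turned right side up, the manifold is a 2-handlebody.

*Step 3: removing the 1-handles.* Give this 2-handlebody a single 0-handle. If it has a 1-handle, choose a circle that passes once over it and misses the attaching regions of the 2-handles. Name this knot. A 2-handle attached along it cancels the 1-handle, whatever its framing. Repeat until no 1-handles remain. ∎

## 5. Proof of Theorem A

Start with the Liouville domain $V$ of Theorem B. We carry out the moves of Proposition 4.1 using toral handles.

Suppose that handles have already been attached in disjoint standard solid tori $N_1,\dots,N_{j-1}\subset\partial V$. In the current boundary, each $N_i$ has been replaced by a solid torus $N_i'$, as shown in the proof of Proposition 3.1. So the next named knot can be isotoped off all the $N_i'$. It can then be isotoped to the core of a standard solid torus $N_j\subset\partial V$ disjoint from the earlier ones. Attach a toral handle in $N_j$.

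After finitely many steps we obtain a Liouville domain $W$ diffeomorphic to $B^4$ with 2-handles attached. If $W$ were Liouville homotopic to a Weinstein domain, then $V$ would be a 2-handlebody by Theorem C. By $(*)$, the map $\pi_1(\partial V)\to\pi_1(V)$ would be onto, contradicting Theorem B. This proves (1) and (2).

*Hyperbolic boundary.* Every closed orientable 3-manifold contains a hyperbolic knot [My]. Attach one more toral handle along such a knot in $\partial W$. Its framing is $-n-1$, with $n$ as large as we like. By Thurston's Dehn surgery theorem, the new boundary is hyperbolic for large $n$. The proofs of (1) and (2) are unaffected.

*Boundary sums.* Let $S$ be a connected Weinstein 4-domain. Form $V\natural S$ using a Weinstein 1-handle attached away from the solid tori $N_j$. The projection
$$\pi_1(V\natural S)=\pi_1(V)*\pi_1(S)\longrightarrow\pi_1(V)$$
sends the image of the boundary group into the image of $\pi_1(\partial V)$. So $V\natural S$ violates $(*)$. By Theorem C, the 2-handlebody $W\natural S$ is not Liouville homotopic to a Weinstein domain.

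Its fundamental group is $\pi_1(S)$. Every finitely presented group occurs as $\pi_1(S)$: attach Weinstein 1-handles for the generators, and Weinstein 2-handles along Legendrian representatives of the relators. Further boundary sums with copies of $D^*S^2$ give infinitely many examples, distinguished by $b_2$. ∎
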